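\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Calabi--Yau manifolds with Zariski dense symmetry]{Calabi--Yau manifolds with Zariski dense birational symmetry and their numerical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
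\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
In every dimension $n\ge 3$ we construct a Calabi--Yau manifold of Picard number $n$ whose birational automorphisms form a Zariski dense subgroup of infinite index in $\GL_n(\ZZ)$. It is a Mori dream space up to the action of this group, but no non-constant polynomial on its N\'eron--Severi space is invariant. We also show that the numerical dimensions of the pseudo-effective classes on this one manifold fill an interval of length $n-O(\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

Kawamata and Okawa \cite{ko} characterized the Mori dream spaces of Calabi--Yau type by the log canonicity of their Cox rings. Two large problems begin where the finite generation of the Cox ring is no longer assumed. One is the conjecture of Schwede and Smith \cite{ss} that Fano type and Calabi--Yau type are detected by Frobenius splittings (see \cite{aa} for recent progress). The other is the cone conjecture of Morrison and Kawamata \cite{mor,kaw}, according to which the cones of divisors of a Calabi--Yau manifold look like those of a Mori dream space modulo birational automorphisms.

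We do not settle either conjecture. Our result is more limited: it concerns which groups and which cones can occur in the second one. For K3 surfaces, abelian varieties and hyperk\"ahler manifolds, the group preserves a polynomial on the N\'eron--Severi space, and the proofs of the cone conjecture rest on this fact. For a strict Calabi--Yau manifold the intersection form changes under flops. Nevertheless an invariant quadratic form appears in the examples of Cantat--Oguiso \cite{co}, Y\'a\~nez \cite{yan} and Hoff--Stenger--Y\'a\~nez \cite{hsy}. We show that in general there is no such invariant.

Fix $n\ge3$ and read indices modulo $n$. Write $(x_1,\dots,x_n)$ for a point of $(\PP^2)^n$, let $F_i(x_i,x_{i+1})$ be a general form of bidegree $(2,1)$, and set
\[
X_n=\{F_1=\dots=F_n=0\}\subset(\PP^2)^n .
\]

\begin{theo}\label{dense}
The variety $X=X_n$ is a strict Calabi--Yau manifold of dimension $n$ and Picard number $n$, with the following properties.
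\begin{enumerate}[(i)]
\item The nef cone is spanned by $n$ base point free divisors. It is a fundamental domain for the action of a subgroup of finite index of $\Bir(X)$ on the effective cone.
\item The image of $\Bir(X)$ in $\GL(\Pic(X))=\GL_n(\ZZ)$ has infinite index, and its Zariski closure is the whole group $\{\det=\pm1\}$.
\end{enumerate}
In particular, every $\Bir(X)$-invariant polynomial on $\mathrm N^1(X)_\RR$ is constant, and the closed movable cone is not semi-algebraic.
\end{theo}

The absence of an invariant form is visible in the growth of linear systems. A pseudo-effective class $D$ is said to have \emph{numerical dimension $\nu$} if $\vol(D+tA)\asymp t^{n-\nu}$ for $0<t\le1$, where $A$ is ample. This is a strong form of the invariant $\nu_{\vol}$ of \cite{leh,les}. For nef classes it is the usual integer. Lesieutre \cite{les} found the value $3/2$ on a Calabi--Yau threefold, and the value $n/2$ occurs in further examples \cite{hs,yan}. On $X_n$ a continuum of values occurs.

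\begin{theo}\label{numdim}
Let $\mu<1<\lambda$ be the positive roots of $S^n-4S^{n-1}-S+1$, and put
\[
\nu_n=n\,\frac{\log(1/\mu)}{\log(\lambda/\mu)} .
\]
Then every real number in $[\nu_n,\,n-\nu_n]$ is the numerical dimension of some pseudo-effective class on $X_n$. Moreover $\nu_n<n/2$ and $\nu_n\le\frac{n}{n-1}\log_4(4n)$.
\end{theo}

For the threefold $X_3$ we have $\nu_3=1.158\ldots$, so the interval contains $[1.16,\,1.84]$.

Let us outline the proofs and indicate where the methods come from. Forgetting one factor of $(\PP^2)^n$ presents $X_n$ as a double cover in codimension one, and the covering involution acts on $\Pic(X_n)$ as a reflection. This construction, and the descent argument which gives Theorem \ref{dense}(i), follow \cite{co}; see also \cite{wan,yan}, and \cite{bclr} for such flops of complete intersection threefolds. The new point is the cyclic arrangement of the bidegrees, which makes the Cartan matrix of the reflections non-symmetrizable. Reflection groups of this kind were introduced in convex geometry by Kac and Vinberg \cite{kv,vin}, and their Zariski closures are studied in general in \cite{adlm}. In our case there is a short direct proof of density, because a Coxeter element has a Pisot number of degree $n$ as an eigenvalue.

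This element and its inverse have different spectral radii. Lesieutre's rescaling argument \cite{les} therefore gives different numerical dimensions to its two extremal eigenvectors. We interpolate between them by infinite words in the group.

Throughout the paper the ground field is $\CC$. The notation $f\asymp g$ means that $f/g$ is bounded above and below by positive constants.

\section{Preliminaries}

We first fix the terminology for manifolds and cones.

\begin{defi}
A \emph{strict Calabi--Yau manifold} is a simply connected smooth projective variety $X$ with $K_X\sim0$ and $\mathrm H^j(X,\OO_X)=0$ for $0<j<\dim X$. We write $\Nef(X)$ for its nef cone and $\Eff(X)$ for the convex cone spanned by the classes of effective divisors.
\end{defi}

A birational automorphism of such an $X$ is an isomorphism in codimension one. Hence it acts on $\Pic(X)$ and preserves $\Eff(X)$ and the volume. The volume is a continuous function on $\mathrm N^1(X)_\RR$, homogeneous of degree $\dim X$. It does not decrease when a pseudo-effective class is added, and it is positive exactly on the big cone, which is the interior of $\Eff(X)$ (\cite[\S2.2]{laz}).

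To compute the Picard group we use the Lefschetz theorem for maps with large fibers.

\begin{prop}[{\cite[Part II, \S1.1]{gm}}]\label{lefschetz}
Let $T$ be a smooth projective variety of dimension $m$ and $g:T\to\PP^N$ a morphism. Let $\delta(k)$ be the dimension of the set of points whose fiber has dimension $k$, with $\delta(k)=-\infty$ if there are none. Put
\[
e=\max_k\,(2k+\delta(k)-m).
\]
Then for a general hyperplane $H$ the map $\pi_j(g^{-1}(H))\to\pi_j(T)$ is bijective for $j<m-e-1$ and surjective for $j=m-e-1$.
\end{prop}

We also need the basic facts on Weyl groups. They do not require symmetrizability.

\begin{prop}[{\cite[Propositions 3.12 and 3.13]{kac}, \cite{vin}}]\label{tits}
Let $\alpha_1,\dots,\alpha_n$ and $d_1,\dots,d_n$ be bases of a real vector space $V$ and of its dual. Assume that the numbers $a_{ij}=d_j(\alpha_i)$ are integers with $a_{ii}=2$, $a_{ij}\le0$ for $i\ne j$, and $a_{ij}=0$ if and only if $a_{ji}=0$. Let $\Gamma$ be the group generated by the reflections $s_i(v)=v-d_i(v)\alpha_i$, and let $C=\{v\mid d_i(v)\ge0\text{ for all }i\}$.
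\begin{enumerate}[(i)]
\item The cone $\Gamma\cdot C$ is convex. Each orbit in it meets $C$ exactly once, and interior points of $C$ have trivial stabilizer.
\item $\Gamma$ is a Coxeter group on the generators $s_i$. For $i\neq j$, the order of $s_is_j$ is two if $a_{ij}=0$ and is infinite if $a_{ij}a_{ji}\ge4$.
\end{enumerate}
\end{prop}

Both theorems depend on the roots of one polynomial.

\begin{lem}\label{poly}
Let $p(S)=S^n-4S^{n-1}-S+1$, where $n\ge3$.
\begin{enumerate}[(i)]
\item $p$ is irreducible over $\QQ$. It has real roots $\lambda>4$ and $\mu\in(0,1)$, and every other root $z$ satisfies $\mu<|z|<1$. Moreover $\lambda\mu>1$.
\item Let $z_1,\dots,z_n$ be the roots. If $\prod_j z_j^{k_j}=1$ with $k_j\in\ZZ$, then $k_1=\dots=k_n$.
\item If we write $p=(S-\lambda)(S-\mu)r$ with $r=\sum_{j=0}^{n-2}r_jS^j$, then every $r_j$ is positive.
\end{enumerate}
\end{lem}

\begin{proof}
(i) On the unit circle we have $|z^n-z+1|\le3<|4z^{n-1}|$. By Rouch\'e's theorem, $n-1$ roots lie in the open unit disc. Since $p(0)=1$ and $p(1)=p(4)=-3$, there are roots $\mu\in(0,1)$ and $\lambda>4$. A non-constant monic factor of $p$ in $\ZZ[S]$ has constant term $\pm1$, so it must vanish at $\lambda$. Thus $p$ is irreducible.

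Every root satisfies $z^{n-1}=(1-z)/(4-z)$. The right hand side maps the disc $|z|\le\mu$ bijectively onto the disc with diameter
\[
\left[\frac{1-\mu}{4-\mu},\ \frac{1+\mu}{4+\mu}\right].
\]
Its absolute value there is therefore at least $(1-\mu)/(4-\mu)=\mu^{n-1}$, with equality only at $z=\mu$. Hence $\mu$ is the only root with $|z|\le\mu$. Finally $\lambda\mu>1$, because the product of all roots is $\pm1$ and the remaining $n-2\ge1$ roots have absolute value less than one.

(ii) This is a known property of Pisot units \cite{mig}; we recall the argument. Suppose that $k_1$ is the largest exponent. After applying an element of the Galois group and renumbering the roots, we may assume that $z_1=\lambda$. From $\prod_j|z_j|=1$ we get $\prod_{j\ge2}|z_j|^{k_1-k_j}=1$. All these exponents are non-negative and $|z_j|<1$, so they all vanish.

(iii) Write $p=\sum p_jS^j=(S-\mu)q$ with $q=\sum q_jS^j$. Then
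\[
q_j=-\mu^{-j-1}\sum_{i\le j}p_i\mu^i .
\]
For $j\le n-2$ the sum is $1$ or $1-\mu$, so $q_j<0$. Since $q=(S-\lambda)r$, we obtain $r_j=-\lambda^{-j-1}\sum_{i\le j}q_i\lambda^i>0$ for $j\le n-2$.
\end{proof}

\section{Proof of Theorem \ref{dense}}

\subsection{The manifolds and their cones of divisors}

This subsection contains the geometric part of the proof. Put $X=X_n$, and let $H_i$ denote the pull-back of the hyperplane class of the $i$-th factor.

The form $F_i$ is linear in $x_{i+1}$. Its three coefficients are general quadrics in $x_i$, so they have no common zero. For fixed $x_i$, the equation $F_i=0$ thus defines a line $\ell_i(x_i)$ in the $(i+1)$-th factor, and the morphism $\ell_i:\PP^2\to(\PP^2)^\vee$ is finite and surjective. For fixed $x_{i+1}$ it defines a conic $Q_i(x_{i+1})$ in the $i$-th factor, and these conics form a general net.

\begin{prop}\label{cy}
$X$ is a strict Calabi--Yau manifold of dimension $n$, and $\Pic(X)=\bigoplus_i\ZZ H_i$.
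\end{prop}

\begin{proof}
Let $T=\{F_1=\dots=F_{n-1}=0\}$. It is a tower of $n-1$ projective line bundles over the first factor. So it is a smooth rational variety of dimension $n+1$ with $\mathrm H^2(T,\ZZ)=\bigoplus_i\ZZ H_i$. By adjunction $-K_T=2H_n+H_1$. Consider
\[
g:T\to\PP^2\times\PP^2,\qquad x\mapsto(x_n,x_1),
\]
and embed the target by $\OO(2,1)$. Then $X$ is the inverse image of a general hyperplane. Hence it is smooth and $K_X\sim0$.

The map $g$ is surjective. Indeed, given $x_1$ and $x_n$, we choose $x_2,\dots,x_{n-2}$ successively on the prescribed lines, and then take $x_{n-1}$ in $\ell_{n-2}(x_{n-2})\cap Q_{n-1}(x_n)$. The general fiber therefore has dimension $n-3$.

Every fiber of $x_1:T\to\PP^2$ is irreducible of dimension $n-1$, and $x_n$ is not constant on it. So every fiber of $g$ has dimension at most $n-2$. The fibers of dimension $n-2$ sweep out a proper closed subset of $T$, so they lie over a set of dimension at most two. Thus $e=n-3$ and $m-e-1=3$ in Proposition \ref{lefschetz}. It follows that $X$ is connected and simply connected, and that $\mathrm H^2(T,\ZZ)\simeq\mathrm H^2(X,\ZZ)$.

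Finally, the sequence $0\to\OO_T(K_T)\to\OO_T\to\OO_X\to0$ gives $\mathrm H^j(X,\OO_X)=0$ for $0<j<n$. In particular $\Pic(X)=\mathrm H^2(X,\ZZ)$.
\end{proof}

Put $V=\mathrm N^1(X)_\RR$, and let $d_1,\dots,d_n$ be the basis dual to $H_1,\dots,H_n$. Define
\begin{equation}\label{reflection}
\alpha_i=2H_i-4H_{i-1}-H_{i+1},\qquad s_i(D)=D-d_i(D)\alpha_i .
\end{equation}

\begin{prop}\label{involutions}
For each $i$ there is a birational involution $\sigma_i$ of $X$ with $\sigma_i^*=s_i$. Moreover $\Nef(X)=\sum_i\RR_{\ge0}H_i$.
\end{prop}

\begin{proof}
Let $Y_i\subset\prod_{j\ne i}\PP^2$ be defined by the equations $F_j$ with $j\ne i-1,i$. It is a tower of projective line bundles over the $(i+1)$-th factor, hence a smooth variety of dimension $n$. The fiber of the projection $\rho_i:X\to Y_i$ is
\[
\ell_{i-1}(x_{i-1})\cap Q_i(x_{i+1}).
\]
This is either a scheme of length two or a line. Let $E_i\subset X$ be the union of the fibers which are lines.

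\setcounter{step}{0}
\begin{step}
We show that $E_i$ is non-empty and has codimension at least two.

Let $C_i$ be the set of pairs $(x_{i-1},x_{i+1})$ with $\ell_{i-1}(x_{i-1})\subset Q_i(x_{i+1})$. The singular members of the net $Q_i$ are parametrized by a plane cubic, and each of them contains one or two lines. Since $\ell_{i-1}$ is finite and surjective, $C_i$ is a closed set of dimension one.

The conditions $(x_{i-1},x_{i+1})\in C_i$ and $x_i\in\ell_{i-1}(x_{i-1})$ define a closed subset of $(\PP^2)^n$ of dimension $2n-4$, which depends only on $F_{i-1}$ and $F_i$. We obtain $E_i$ from it by imposing the other $n-2$ equations. These are general members of base point free systems, so $\dim E_i\le n-2$.

If $n=3$, then $Y_i$ is an ample divisor in $\PP^2\times\PP^2$, so it meets $C_i$. If $n\ge4$, then $(x_{i-1},x_{i+1}):Y_i\to\PP^2\times\PP^2$ is surjective, by the argument used for $g$ above. In both cases $E_i$ is non-empty.

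A line $L_i$ contracted by $\rho_i$ satisfies $D\cdot L_i=d_i(D)$ for all $D\in V$. As the $H_i$ are base point free, this determines the nef cone.
\end{step}

\begin{step}
We compute the action of the covering involution.

By Step 1, $\rho_i$ becomes a finite double cover after closed subsets of codimension at least two are removed from $X$ and $Y_i$. Let $\sigma_i$ be its involution. Then $\sigma_i^*H_j=H_j$ for $j\ne i$, and $H_i+\sigma_i^*H_i=\rho_i^*\rho_{i*}H_i$.

The class of $X$ in $Y_i\times\PP^2$ is $(2H_{i-1}+H_i)(2H_i+H_{i+1})$. So $\rho_{i*}H_i$ is the coefficient of $H_i^2$ in
\[
H_i(2H_{i-1}+H_i)(2H_i+H_{i+1}),
\]
which is $4H_{i-1}+H_{i+1}$. Therefore $\sigma_i^*H_i=-H_i+4H_{i-1}+H_{i+1}=s_i(H_i)$.
\end{step}
\end{proof}

Let $W\subset\Bir(X)$ be generated by the $\sigma_i$, and let $\Gamma\subset\GL(V)$ be generated by the $s_i$. The matrix $(d_j(\alpha_i))$ is circulant, with eigenvalues $2-4\zeta^{-1}-\zeta\ne0$ for $\zeta^n=1$. Hence Proposition \ref{tits} applies with $C=\Nef(X)$. It shows that the defining relations of $\Gamma$ are
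\begin{equation}\label{relations}
s_i^2=1,\qquad s_is_j=s_js_i\quad(j\ne i\pm1).
\end{equation}
The involution $\sigma_i$ changes only $x_i$, by a rule which involves only $x_{i-1},x_i,x_{i+1}$. So the $\sigma_i$ satisfy the same relations, and $W$ acts faithfully on $V$.

\begin{proof}[Proof of Theorem \ref{dense}(i)]
Put $h=\sum_id_i$. The class of $X$ in $(\PP^2)^n$ is invariant under the cyclic permutation of the factors. Thus $h(D)$ is a fixed positive multiple of $D\cdot(\sum_iH_i)^{n-1}$, and $h$ is non-negative on effective classes.

Let $D$ be the class of an effective integral divisor. If $d_i(D)<0$ for some $i$, then $s_i(D)$ is effective and
\[
h(s_i(D))=h(D)+3d_i(D)<h(D).
\]
After finitely many such replacements we reach a nef class. Since $\Gamma\cdot\Nef(X)$ is convex and the $H_i$ are effective, we conclude that
\begin{equation}\label{eff}
\Eff(X)=\Gamma\cdot\Nef(X).
\end{equation}
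By Proposition \ref{tits}, $\Nef(X)$ is a fundamental domain for $W$.

It remains to see that $W$ has finite index. Let $\beta\in\Bir(X)$. The pull-back of the ample cone by $\beta$ is an open subset of $\Eff(X)$. By \eqref{eff} it meets the interior of one of the countably many translates of $\Nef(X)$. So for some $w\in W$ the map $\beta w$ pulls an ample divisor back to an ample divisor. As $\beta w$ is an isomorphism in codimension one, it is an automorphism. Thus $\Bir(X)=\Aut(X)\cdot W$. The group $\Aut(X)$ permutes the $H_i$, so it preserves the polarization $\sum_iH_i$. It is finite because $\mathrm H^0(X,T_X)=\mathrm H^0(X,\Omega_X^{n-1})=0$.
\end{proof}

\begin{rem}
By \eqref{eff}, the closed movable cone of $X$ is its pseudo-effective cone. Since it contains infinitely many chambers, $X$ is not a Mori dream space in the sense of \cite{hk}. On the other hand, the multi-section ring of $H_1,\dots,H_n$ is finitely generated, as these divisors are base point free. So \eqref{eff} also shows that the Cox ring is generated in finitely many $\Gamma$-orbits of degrees.
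\end{rem}

\subsection{Zariski density}\label{density}

We now study the linear group $\Gamma$. Let $\tau\in\GL(V)$ be given by $\tau(H_i)=H_{i+1}$, and put $c=s_1\tau$. Then
\[
c(H_j)=H_{j+1}\quad(1\le j<n),\qquad c(H_n)=-H_1+H_2+4H_n .
\]
Hence there is an identification
\begin{equation}\label{ident}
\Pic(X)=\ZZ[S]/(p),\qquad H_j=S^{j-1}\quad(1\le j\le n),
\end{equation}
under which $c$ is multiplication by $S$. Since $\tau s_i\tau^{-1}=s_{i+1}$, the element
\[
\varphi=c^n=s_1s_2\cdots s_n
\]
belongs to $\Gamma$.

\begin{proof}[Proof of Theorem \ref{dense}(ii)]
Let $G\subset\{\det=\pm1\}$ be the Zariski closure of $\Gamma$ in $\GL(V_\CC)$, and $\mathfrak g$ its Lie algebra. We use a basis of $V_\CC$ consisting of eigenvectors of $c$. In this basis $\varphi$ is diagonal with entries $z_1^n,\dots,z_n^n$.

By Lemma \ref{poly}(ii), every character of the diagonal torus which is trivial on $\varphi$ is a power of the determinant. So $G$ contains the diagonal torus of $\SL_n$. Consequently $\mathfrak g$ is the sum of the space $\mathfrak t$ of traceless diagonal matrices and some of the root spaces.

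Let $(u_j)$ and $(v_j)$ be the coordinates of the vector $\alpha_1$ and of the covector $d_1$. Since $p$ is irreducible, every non-zero rational vector or covector is cyclic for $c$. Thus all $u_j$ and $v_j$ are non-zero. Also $\sum_ju_jv_j=2$.

For $t=\mathrm{diag}(t_1,\dots,t_n)\in\mathfrak t$ and $j\ne k$, the $(j,k)$ entry of $s_1ts_1\in\mathfrak g$ is
\[
u_jv_k\Bigl(\sum_lu_lv_lt_l-t_j-t_k\Bigr).
\]
Suppose that it vanishes for all $t\in\mathfrak t$. Then the $n$ coefficients of the linear form in parentheses are equal. Their sum is zero, so they all vanish. This gives $u_lv_l=0$ for $l\ne j,k$, which is impossible since $n\ge3$. Hence $\mathfrak g$ contains every root space, and $G\supset\SL_n$. As $\det s_1=-1$, we get $G=\{\det=\pm1\}$.

By \eqref{relations}, sending $s_3,\dots,s_n$ to $1$ defines a surjection from $\Gamma$ onto the infinite dihedral group. A subgroup of finite index in $\GL_n(\ZZ)$ has Kazhdan's property (T) for $n\ge3$, so it has no such quotient \cite{bhv}. Thus $\Gamma$ has infinite index. The image of $\Bir(X)$ contains $\Gamma$ with finite index, and (ii) follows.

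For the last assertions of the theorem, note that $G$ is transitive on $V_\CC\setminus\{0\}$. So invariant polynomials are constant. If the closed movable cone were semi-algebraic, the Zariski closure of its boundary would be a $G$-invariant subset different from $\{0\}$, $V_\CC$ and the empty set, a contradiction.
\end{proof}

\section{Numerical dimension revisited}

We keep the notation of \S\ref{density}, and regard elements of $V$ as real polynomials modulo $p$ by \eqref{ident}. Fix a norm $|\cdot|$ on $V$. With $r$ as in Lemma \ref{poly}, put
\[
P^+=(S-\mu)r,\qquad P^-=(\lambda-S)r,\qquad a=\lambda^n,\qquad b=\mu^{-n}.
\]
Let $l^+$ and $l^-$ be the linear forms given by evaluation at $\lambda$ and at $\mu$. Then $\varphi P^+=aP^+$ and $\varphi^{-1}P^-=bP^-$, while $l^\pm(P^\pm)>0$ and $l^\pm(P^\mp)=0$. By Lemma \ref{poly}(i),
\begin{equation}\label{limits}
\lim_{m\to\infty}a^{-m}\varphi^m=\Pi^+,\qquad\lim_{m\to\infty}b^{-m}\varphi^{-m}=\Pi^-,
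\end{equation}
where $\Pi^\pm(v)=l^\pm(v)P^\pm/l^\pm(P^\pm)$.

\begin{lem}\label{eigen}
The classes $P^\pm$ are pseudo-effective, and every combination of them with positive coefficients is big. Moreover $l^+(s_1P^-)>0$ and $l^-(s_1P^+)>0$.
\end{lem}

\begin{proof}
Since $l^\pm(H_1)=1$, applying \eqref{limits} to $H_1$ shows that $P^\pm$ are pseudo-effective. By Lemma \ref{poly}(iii), $P^++P^-=(\lambda-\mu)r$ is a positive combination of $H_1,\dots,H_{n-1}$. So it is the pull-back of an ample class by the generically finite morphism $\rho_n$, and it is big. This proves the first assertion.

We have $\alpha_1=1-S^n$ in $V$. The form $d_1$ takes the constant term of the representative of degree less than $n$. Hence \eqref{reflection} gives
\[
l^+(s_1P^-)=\lambda r_0(\lambda^n-1)>0,\qquad l^-(s_1P^+)=\mu r_0(1-\mu^n)>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{numdim}]
Observe that $\nu_n=n\log b/(\log a+\log b)$. Since $\lambda\mu>1$ we have $a>b$, so $\nu_n<n/2$. If $\mu\le1-1/n$, then $\mu^{n-1}=(1-\mu)/(4-\mu)\ge1/(4n)$. Otherwise $\mu^{n-1}>(1-1/n)^{n-1}>1/3$. In either case $(n-1)\log(1/\mu)\le\log(4n)$. Together with $\lambda/\mu>4$, this gives the stated bound for $\nu_n$.

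Now fix $\nu$ with $\nu_n<\nu<n-\nu_n$. The endpoints are treated at the end.

\setcounter{step}{0}
\begin{step}
We construct two elements of $\Gamma$ which contract the same pair of cones, with their rates exchanged.

Choose closed convex cones $K^\pm$ with $P^\pm$ in their interiors, such that $l^\pm$ is positive on $K^\pm\setminus\{0\}$. By Lemma \ref{eigen} we can take them so narrow that $v+w$ is big for all unit vectors $v\in K^+$ and $w\in K^-$. By compactness,
\begin{equation}\label{compact}
\vol(v+w)\asymp1\qquad\text{for all such }v,w .
\end{equation}

Say that a linear map \emph{contracts} $K^\pm$ if it sends $K^\pm\setminus\{0\}$ into the interior of $K^\pm$. This is an open condition, and $\Pi^\pm$ contracts $K^\pm$. For a positive integer $M$ put
\[
R^+=\varphi^Ms_1\Pi^-s_1\varphi^M,\qquad R^-=\varphi^{-M}s_1\Pi^+s_1\varphi^{-M}.
\]
As $M\to\infty$, the map $a^{-2M}R^+$ tends to $\Pi^+s_1\Pi^-s_1\Pi^+$. This is a positive multiple of $\Pi^+$ by Lemma \ref{eigen}. In the same way $b^{-2M}R^-$ tends to a positive multiple of $\Pi^-$. Fix $M$ such that $R^\pm$ contracts $K^\pm$.

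For a positive integer $N$, define elements of $\Gamma$ by
\[
h_1=\varphi^N,\qquad h_2=\varphi^Ms_1\varphi^{-N}s_1\varphi^M .
\]
As $N\to\infty$ we have
\[
a^{-N}h_1\to\Pi^+,\quad b^{-N}h_2\to R^+,\quad b^{-N}h_1^{-1}\to\Pi^-,\quad a^{-N}h_2^{-1}\to R^- .
\]
So for all large $N$, both $h_i$ contract $K^+$ and both $h_i^{-1}$ contract $K^-$. For unit vectors $v\in K^+$ and $w\in K^-$ we obtain
\begin{equation}\label{rates}
|h_1v|\asymp a^N,\quad|h_2v|\asymp b^N,\quad|h_1^{-1}w|\asymp b^N,\quad|h_2^{-1}w|\asymp a^N,
\end{equation}
with constants independent of $N$, $v$ and $w$. Moreover there is a compact subset $\Omega$ of the interior of $K^+$, independent of $N$, which contains $P^+$ and all the vectors $h_iv/|h_iv|$.
\end{step}

\begin{step}
We choose an infinite word in $h_1$ and $h_2$ adapted to $\nu$.

There is a constant $C$ such that $Cv-v'\in K^+$ for all $v,v'\in\Omega$. If $g\in\GL(V)$ satisfies $gK^+\subset K^+$, it follows that $l^+(gv')\le C\,l^+(gv)$. Since $l^+$ is comparable to the norm on $K^+$,
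\begin{equation}\label{distort}
|gv|\asymp|gP^+|\qquad(v\in\Omega),
\end{equation}
with constants independent of $g$ and $v$.

Fix a big class $A'\in K^-$. It exists because $P^-$ is pseudo-effective and interior to $K^-$. For a sequence $i_1,i_2,\dots$ in $\{1,2\}$, set $g_0=1$ and
\[
g_k=h_{i_1}\cdots h_{i_k},\qquad a_k=|g_kP^+|,\qquad b_k=|g_k^{-1}A'| .
\]
By \eqref{rates} and \eqref{distort},
\begin{equation}\label{increments}
\Bigl(\log\frac{a_k}{a_{k-1}},\ \log\frac{b_k}{b_{k-1}}\Bigr)=
\begin{cases}
N(\log a,\log b)+O(1)&\text{if }i_k=1,\\
N(\log b,\log a)+O(1)&\text{if }i_k=2.
\end{cases}
\end{equation}
The error is bounded independently of $N$, $k$ and the sequence.

Put $e_k=(n-\nu)\log b_k-\nu\log a_k$. The assumption on $\nu$ says exactly that
\[
(n-\nu)\log b-\nu\log a<0<(n-\nu)\log a-\nu\log b .
\]
We may therefore fix $N$ so large that $e_k<e_{k-1}$ whenever $i_k=1$, and $e_k>e_{k-1}$ whenever $i_k=2$. We may also require that $a_k\ge2a_{k-1}$ and $b_k\ge2b_{k-1}$. From now on constants may depend on this $N$.

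Define the sequence inductively: take $i_k=1$ if $e_{k-1}\ge0$, and $i_k=2$ otherwise. The differences $e_k-e_{k-1}$ are bounded by \eqref{increments}, so $e_k$ stays bounded. In other words,
\begin{equation}\label{balance}
b_k^{\,n-\nu}\asymp a_k^{\,\nu}.
\end{equation}
\end{step}

\begin{step}
We construct the class $D$ and estimate the volume.

Let $K$ be the intersection of $K^+$ with the pseudo-effective cone. The cones $g_kK$ are closed, non-zero and decreasing. So their intersection contains a unit vector $D$, which is pseudo-effective.

Since $g_k^{-1}D\in h_{i_{k+1}}K^+$, we can write $g_k^{-1}D=\epsilon_kv_k$ with $\epsilon_k>0$ and a unit vector $v_k\in\Omega$. Then $1=\epsilon_k|g_kv_k|$, and \eqref{distort} gives $\epsilon_k\asymp a_k^{-1}$. Similarly $g_k^{-1}A'=b_kw_k$ with a unit vector $w_k\in K^-$.

Put $t_k=\epsilon_k/b_k\asymp(a_kb_k)^{-1}$. Then
\[
g_k^{-1}(D+t_kA')=\epsilon_k(v_k+w_k).
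\]
The volume is invariant under $\Gamma$. Hence \eqref{compact} and \eqref{balance} yield
\[
\vol(D+t_kA')\asymp a_k^{-n}\asymp(a_kb_k)^{-(n-\nu)}\asymp t_k^{\,n-\nu}.
\]
The numbers $t_k$ tend to zero, and $t_k\asymp t_{k+1}$ by \eqref{increments}. As $\vol(D+tA')$ is non-decreasing in $t$, we get $\vol(D+tA')\asymp t^{n-\nu}$ on every bounded interval of positive $t$.

If $A$ is ample, there is $C'>0$ such that $C'A-A'$ and $C'A'-A$ are pseudo-effective. So the same estimate holds for $\vol(D+tA)$, and $D$ has numerical dimension $\nu$.

For $\nu=\nu_n$, take $i_k=1$ for all $k$. Then $a_k\asymp a^{Nk}$ and $b_k\asymp b^{Nk}$ by \eqref{limits}, so \eqref{balance} holds and the above argument applies with $D=P^+$. Exchanging the roles of $\varphi$ and $\varphi^{-1}$ shows that $P^-$ has numerical dimension $n-\nu_n$.
\end{step}
\end{proof}

\end{document}
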